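\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\Oo}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\tA}{\tilde A}
\newcommand{\tQ}{\tilde Q}
\newcommand{\tP}{\tilde P}
\newcommand{\tG}{\tilde G}
\newcommand{\tE}{\tilde E}
\newcommand{\tu}{\tilde u}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Gauge classes of time-dependent connections]{Determination of the
Gauge Class of a Time-Dependent Connection from Linear Waves}
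\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Dirichlet-to-Neumann map of the wave equation determines a smooth
time-dependent Hermitian connection of any rank, and a matrix potential, up
to a gauge transformation. We prove this in the whole region allowed by the
finite speed of propagation, when the measurement lasts longer than twice
the diameter of the domain. For compactly supported coefficients, plane
waves from $n+1$ directions determine the gauge class with Lipschitz
stability.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We study the recovery of a time-dependent gauge field inside a bounded
domain $\Omega\subset\R^n$, $n\geq2$, with smooth boundary, from
measurements of linear waves on $\partial\Omega$. A field
$u(t,x)\in\C^N$ coupled to a connection $A=A_0\,dt+\sum_jA_j\,dx^j$ and to
a potential $Q$ satisfies
\begin{equation}\label{wave}
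Pu:=(\partial_t+A_0)^2u-\sum_{j=1}^n(\partial_j+A_j)^2u+Qu=0 .
\end{equation}
By a \emph{pair} $(A,Q)$ we mean smooth $N\times N$ matrix functions of
$z=(t,x)$, with the $A_\mu$ skew-Hermitian and $Q$ Hermitian. Thus $P$ is
formally self-adjoint. With $\Box=\partial_t^2-\Delta$, $A^0=A_0$ and
$A^j=-A_j$, we have
\begin{equation}\label{expanded}
P=\Box+2A^\mu\partial_\mu+q,\qquad q=\partial_\mu A^\mu+A_\mu A^\mu+Q .
\end{equation}
Let $\Sigma=(-T,T)\times\partial\Omega$, and let $\nu$ be the outer unit
normal. Given $f\in C_0^\infty(\Sigma)$, let $u$ be the solution of
\eqref{wave} with $u|_\Sigma=f$ that vanishes near $t=-T$. The measurements
are described by the Dirichlet-to-Neumann map
\[
\Lambda f:=(\partial_\nu+A(\nu))u|_\Sigma .
\]
Waves travel with unit speed, so $\Lambda$ depends only on the coefficients
in the \emph{causal region}
\begin{equation}\label{causal}
\D:=\{(t,x)\in\R\times\overline\Omega:\ |t|+\dist(x,\partial\Omega)<T\}.
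\end{equation}

The inverse problem is to recover $(A,Q)$ in $\D$ from $\Lambda$. For
time-independent coefficients it is solved by the boundary control method
\cite{Be}; see \cite{KOP} for connections of any rank. That method rests on
Tataru's unique continuation theorem \cite{Ta} and extends to coefficients
analytic in time \cite{Es}, but the theorem fails for smooth coefficients
\cite{Al}. In the smooth case, the classical approach is to extract light
ray transforms from geometric optics solutions. It gives uniqueness for a
scalar potential \cite{St89,RSj} and for an abelian connection
\cite{Sa,FIKO}, support theorems \cite{St17}, and logarithmic stability
\cite{Ki,BB}. It also recovers a matrix potential when the connection is
zero or independent of time \cite{MV,FOS}. A different method, based on
controllability and on unique continuation outside a light cone, was
developed in \cite{AFO1,AFO2} for scalar potentials on Lorentzian manifolds.
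Lipschitz stability for scalar equations, from plane or spherical waves
observed at a final time, is proved in \cite{KRS1,KRS2}. We also mention the
recent works \cite{ORS1,ORS2,FO} on the Lorentzian Calder\'on problem and on
formally determined versions of it.

To our knowledge, these results leave two questions open. The first is the
recovery of a time-dependent connection of rank $N\geq2$. This was achieved
in \cite{CLOP} for a \emph{cubic} wave equation, and it is pointed out there
that only abelian results exist for the linear one. The second is the
recovery in the whole causal region, already for $N=1$. In \cite{FIKO}, for
instance, $T>\diam\Omega$ and the coefficients are assumed known outside a
proper subset of $\D$. Both questions are raised in \cite{CLOP}, for
measurements near a single world line. We answer them for measurements on
the boundary.

The recovery is possible only up to the following transformations.

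\begin{definition}\label{def:gauge}
Two pairs $(A,Q)$ and $(\tA,\tQ)$ are \emph{gauge equivalent} in a set if
there is a smooth $U(N)$-valued function $\phi$ on that set such that
$\tP=\phi^{-1}P\phi$, that is,
\begin{equation}\label{gauge}
\tA=\phi^{-1}d\phi+\phi^{-1}A\phi,\qquad \tQ=\phi^{-1}Q\phi .
\end{equation}
\end{definition}

Objects bearing a tilde always refer to $(\tA,\tQ)$. Our main result is the
following.

\begin{theorem}\label{thm:main}
Let $(A,Q)$ and $(\tA,\tQ)$ be pairs on $\R\times\overline\Omega$, and let
$T>\diam\Omega$. Then $\Lambda=\tilde\Lambda$ if and only if the two pairs
are gauge equivalent in $\D$ via some $\phi$ with $\phi|_\Sigma=I$.
\end{theorem}

There is no assumption of smallness or analyticity, no condition on the
supports, and no convexity assumption on $\Omega$.

We next turn to stability. For $m\in\mathbb N$ and $M>0$, let
$\mathcal U_{m,M}$ be the class of pairs on $\R^{1+n}$ supported in
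$\{|t|\leq1,\ |x|\leq1\}$ with $\|A\|_{C^m}+\|Q\|_{C^m}\leq M$. Let
$\langle A,Q\rangle$ be the class of all pairs equivalent to $(A,Q)$ in
$\R^{1+n}$ via a gauge equal to $I$ outside a compact set. We measure the
distance between two classes through the coefficients in \eqref{expanded}:
\[
\mathbf d(\langle A,Q\rangle,\langle\tA,\tQ\rangle):=
\inf\big(\|A'-A''\|_{L^2}+\|q'-q''\|_{L^2}\big),
\]
where $(A',Q')$ and $(A'',Q'')$ run over the two classes.

Fix directions $\omega_0,\dots,\omega_n\in S^{n-1}$ that do not lie in one
affine hyperplane, and let $H$ be the Heaviside function. The matrix
solution of \eqref{wave} that equals $H(t-x\cdot\omega_j-s)I$ for $t<-1$ has
the form
\[
U_j=u_j(t,x,s)\,H(t-x\cdot\omega_j-s),
\]
with $u_j$ smooth up to the front; see Section~\ref{sec:forward}. We observe
these waves after they have crossed the medium, and set
\begin{gather*}
\|U-\tilde U\|_*:=\max_{0\leq j\leq n}\|u_j-\tu_j\|_{C^2(\M_j)},\\
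\M_j:=\{(t,x,s):\ 2\leq t\leq3,\ |x|\leq8,\ -6\leq s\leq t-x\cdot\omega_j\}.
\end{gather*}
The waves are free for $t>1$, so these data are determined by finitely many
functions of $n+1$ variables, like the unknown. Finally, let $S$ be the
scattering operator, which takes the Cauchy data of a solution at $t=-2$ to
its Cauchy data at $t=2$. Its norm is taken on
$H^1(\R^n)\times L^2(\R^n)$.

\begin{theorem}\label{thm:stab}
There is $m=m(n)$ such that, for all $(A,Q),(\tA,\tQ)\in\mathcal U_{m,M}$,
\[
\mathbf d(\langle A,Q\rangle,\langle\tA,\tQ\rangle)\leq C\|U-\tilde U\|_*,
\]
where $C$ depends only on $n$, $N$, $M$ and the directions. More precisely,
some $(A',Q')\in\langle\tA,\tQ\rangle$ satisfies
\begin{equation}\label{stab}
\|A-A'\|_{L^2}+\|q-q'\|_{L^2}\leq C\|U-\tilde U\|_* .
\end{equation}
For any $0<\mu<1$, the right-hand side can be replaced by
$C\|S-\tilde S\|^\mu$ if $m$ and $C$ are allowed to depend on $\mu$.
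\end{theorem}

We handle the gauge by the method that McDowall, Stefanov and Tamasan
\cite{MST} introduced for stationary transport. There, the most singular
part of the data is the attenuation along rays. The quotient of two
attenuations is a \emph{trial gauge}, whose failure to be trivial at the
exit is controlled by the data. Spreading this defect along the rays, in a
larger domain, yields a representative for which the next terms of the
singular expansion can be compared.

For \eqref{wave}, the attenuation is replaced by the parallel transport
along light rays. Our gauges may not depend on a direction, so we build the
trial gauge from a single family of rays. The next term of the expansion
cannot be read off pointwise. We estimate it by a weighted energy inequality
on the wave fronts, in the manner of \cite{BK,RS,KRS1,KRS2}. This gives
Theorem~\ref{thm:stab}. For Theorem~\ref{thm:main} we first determine the
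gauge class near $t=0$ by adapting the argument of \cite{AFO1}. We then
apply the same energy inequality inside light cones, to spherical waves, and
reach every point of $\D$.

Below, $\nabla$ is the gradient in $x$, $\partial$ is the gradient in
$(t,x)$, and $(\cdot,\cdot)$ is the $L^2$ product in spacetime.

\section{Transportation of the data from $\partial\Omega$ to the
exterior}\label{sec:exterior}

We first reduce Theorem~\ref{thm:main} to a problem in the whole space. This
requires the jets of the coefficients at the boundary; see \cite{SY} for the
scalar case.

\begin{lemma}\label{lem:jets}
Assume that $\Lambda=\tilde\Lambda$. After gauge transformations equal to
$I$ on $\Sigma$, the differences $A-\tA$ and $Q-\tQ$ vanish to infinite
order on $\Sigma$.
\end{lemma}

\begin{proof}
Let $(z',r)$ be boundary normal coordinates, with $z'\in\Sigma$ and
$r=\dist(x,\partial\Omega)$. Solve $\partial_r\phi+A(\partial_r)\phi=0$ with
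$\phi|_{r=0}=I$, and extend $\phi$ to $\Omega$ by replacing $r$ with a
compactly supported function equal to $r$ near $0$. Doing the same for
$\tA$, we may assume that $A(\partial_r)=\tA(\partial_r)=0$ near $\Sigma$.
Write $P-\tP=2\alpha^\mu\partial_\mu+\beta$.

Let $u$ solve $Pu=0$ and vanish near $t=-T$, and let $v$ solve $\tP v=0$ and
vanish near $t=T$. If $\tu$ is the forward solution for $\tP$ with the
Dirichlet data of $u$, then $u-\tu$ has zero Cauchy data on $\Sigma$.
Green's formula gives
\begin{equation}\label{green}
((P-\tP)u,v)=(\tP(\tu-u),v)=0 .
\end{equation}

Let $\Phi_0$ be a real function near a point of $\Sigma$ with
\[
b^2:=|\nabla_{\partial\Omega}\Phi_0|^2-(\partial_t\Phi_0)^2>0,\qquad b>0 .
\]
The eikonal equation can be solved to infinite order at $r=0$ by
$\Phi=\Phi_0+ibr+O(r^2)$. Since $\partial_r\Phi\neq0$, the transport
equations can also be solved to infinite order there. We obtain functions
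$e^{i\lambda\Phi}(a+O(\lambda^{-1}))$, supported near the point, which solve
$Pu=O(\lambda^{-\infty})$. Here $a|_{r=0}=\chi(z')c$, with an arbitrary
cutoff $\chi$ and $c\in\C^N$. By the energy estimate, the forward solution
with the same Dirichlet data differs from such a function by
$O(\lambda^{-\infty})$. Construct $v$ for $\tP$ in the same way, with a
vector $\tilde c$.

Suppose that $\alpha=r^k\alpha_k(z')+O(r^{k+1})$ and
$\beta=r^{k-1}\beta_{k-1}(z')+O(r^k)$. This holds for $k=0$, with
$\beta_{-1}=0$. Multiply \eqref{green} by $\lambda^k$ and let
$\lambda\to\infty$. As $\chi$, $c$ and $\tilde c$ are arbitrary, we get
\[
\frac{2i\,k!}{(2b)^{k+1}}\,\alpha_k^\mu\partial_\mu\Phi_0
+\frac{(k-1)!}{(2b)^k}\,\beta_{k-1}=0,
\]
where the second term is absent for $k=0$. Replacing $\Phi_0$ by $-\Phi_0$
shows that each term vanishes. The form $\alpha_k$ is tangential, and
$d\Phi_0$ ranges over an open set of covectors. Hence $\alpha_k=0$ and
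$\beta_{k-1}=0$, and the lemma follows by induction.
\end{proof}

Assume that $\Lambda=\tilde\Lambda$. By Lemma~\ref{lem:jets}, the two pairs
have smooth extensions to $\R^{1+n}$ that agree in
\[
\Oo:=(-T,T)\times(\R^n\setminus\overline\Omega).
\]
Let $G$ be the retarded Green operator of $P$. Its adjoint $G^*$ is the
advanced one, because $P$ is formally self-adjoint. Both act continuously on
compactly supported distributions.

\begin{proposition}\label{prop:exterior}
For every $f\in\mathcal E'(\Oo)$ we have $Gf=\tG f$ and $G^*f=\tG^*f$ in
$\Oo$.
\end{proposition}

\begin{proof}
Let $f\in C_0^\infty(\Oo)$ and $u=Gf$. Let $\tu$ be the forward solution of
$\tP\tu=0$ in $(-T,T)\times\Omega$ with $\tu=u$ on $\Sigma$. Since
$\Lambda=\tilde\Lambda$, the normal derivatives of $u$ and $\tu$ agree as
well. The function $v$ equal to $\tu$ in $\Omega$ and to $u$ outside
therefore solves $\tP v=f$ for $t<T$. Hence $v=\tG f$, and $Gf=\tG f$ in
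$\Oo$. The remaining statements follow by taking adjoints and by density.
\end{proof}

\section{The forward problem for progressing waves}\label{sec:forward}

We recall the singular expansion of plane and spherical waves. A
\emph{phase} is a function $\rho=t-\ell(x)$, where $\ell=x\cdot\omega$ with
$|\omega|=1$, or $\ell=|x-y|$. Set
\[
X:=\partial_t+\nabla\ell\cdot\nabla,\qquad \T:=2\big(X+A(X)\big)+\Delta\ell .
\]
The vector field $X$ is tangent to the level sets of $\rho$. For a smooth
matrix function $a$ and a distribution $h$ on $\R$,
\begin{equation}\label{wkb}
P\big(a\,h(\rho)\big)=(Pa)\,h(\rho)+(\T a)\,h'(\rho).
\end{equation}
Let $\Pi$ be the parallel transport along $X$, that is, the unitary solution
of $X\Pi+A(X)\Pi=0$, normalized as follows.

\smallskip\noindent\emph{Plane waves.} Here the pair belongs to
$\mathcal U_{m,M}$. We take $\Pi=I$ for $t\leq-1$, and $R:=\Pi$. The wave
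$U_s$ is the solution of $PU_s=0$ equal to $H(\rho-s)I$ for $t<-1$.

\smallskip\noindent\emph{Spherical waves.} We take $\Pi=I$ on the axis
$x=y$, and
\[
R:=\chi(\ell)\,\ell^{-(n-1)/2}\,\Pi,
\]
where $\chi(\ell)=0$ for $\ell\leq r_0/2$ and $\chi(\ell)=1$ for
$\ell\geq r_0$, with a fixed $r_0>0$. The wave is $U_s:=Gf_s$, where
\begin{equation}\label{source}
f_s:=(\T R)\,\delta(\rho-s)
=2\chi'(\ell)\,\ell^{-(n-1)/2}\,\Pi\,\delta(\rho-s).
\end{equation}

In both cases $R$ is invertible and $\T R=0$, provided that $\ell\geq r_0$
in the spherical case.

\begin{proposition}\label{prop:waves}
We have $U_s=u(z,s)H(\rho-s)$, where $u$ is smooth on $\{\rho(z)\geq s\}$
and $Pu=0$ there. On $\rho=s$,
\begin{equation}\label{traces}
u=R,\qquad-\partial_su=R_1,\qquad\text{where}\quad\T R_1=-PR .
\end{equation}
For plane waves, the $C^l$ norm of $u$ on a compact set is bounded uniformly
over $\mathcal U_{m,M}$ if $m$ is large enough, depending on $l$ and $n$.
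\end{proposition}

\begin{proof}
Let $R_0=R$, and solve $\T R_{k+1}=-PR_k$ along the rays. We take
$R_{k+1}=0$ for $t\leq-1$ in the plane case, and for $\ell\leq r_0/2$ in the
spherical case. By \eqref{wkb},
\[
P\sum_{k=0}^KR_k\frac{(\rho-s)_+^k}{k!}
=(\T R)\,\delta(\rho-s)+(PR_K)\frac{(\rho-s)_+^K}{K!}.
\]
The last term is of class $C^{K-1}$ in $(z,s)$, is supported in
$\{\rho\geq s\}$, and vanishes in the far past. The difference between $U_s$
and the sum is the retarded solution with the opposite of this term as its
source. It is supported in $\{\rho\geq s\}$, and by energy estimates it is
of class $C^l$ when $K$ is large. Only finitely many derivatives of the
coefficients enter its $C^l$ bound. All the statements follow.
\end{proof}

If $u$ satisfies $Pu=0$ and \eqref{traces}, then $\phi u$ satisfies the same
relations for $\phi P\phi^{-1}$, with $\phi R$ and $\phi R_1$ in place of
$R$ and $R_1$. We call these gauge transforms progressing waves too.

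\section{Preliminary estimates}\label{sec:estimates}

The estimate of this section is used in both theorems. Given a point
$p=(t_p,x_p)$ and $t_1>t_p$, consider the truncated cone
\[
Z:=\{(t,x):\ t_p+|x-x_p|\leq t\leq t_1\},
\]
and a compact set $Y\subset Z$. Let $\rho_0,\dots,\rho_J$ be phases whose
vector fields $X_0,\dots,X_J$ span $\R^{1+n}$ at every point of $Y$. For
spherical phases we require $\ell_j\geq r_0$ on $Y$. Let $u_j$ and $u_j'$ be
progressing waves with phase $\rho_j$ for two operators $P$ and $P'$, and
let $w_j=u_j-u_j'$. The parameter $s$ ranges over the interval $\rho_j(Z)$.

\begin{proposition}\label{prop:key}
Let $\eps\geq0$, and assume that
\begin{enumerate}
\item[(i)] $P=P'$ and $w_j=0$ in $Z\setminus Y$, for all $j$;
\item[(ii)] on $Z\cap\{t=t_1\}$, the functions $w_j$, $\partial_sw_j$ and
their first derivatives in $z$ are bounded by $\eps$, for all $j$;
\item[(iii)] for the phase $\rho_0$, the derivatives of $R-R'$ of order at
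most two are bounded by $\eps$ on $Y$.
\end{enumerate}
Then
\[
\|A-A'\|_{L^2(Z)}+\|q-q'\|_{L^2(Z)}\leq C\eps .
\]
The constant depends only on $Z$, $Y$, the phases, and bounds over $Y$ for
the coefficients, for $R^{-1}$ and $(R')^{-1}$, and for the $C^2$ norms of
the waves.
\end{proposition}

\begin{proof}
Let $\alpha=A-A'$, $\beta=q-q'$ and $F=|\alpha|+|\beta|$. Fix $j$ and $s$,
and let $w$ be either $w_j$ or $\partial_sw_j$. We have
$Pw_j=-(P-P')u_j'$, and the coefficients do not depend on $s$. Hence, in
$Z\cap\{\rho_j\geq s\}$,
\begin{equation}\label{ineq}
|\Box w|\leq C(|w|+|\partial w|+F).
\end{equation}
For $\sigma\geq1$ let
$\mathsf e=|\partial_tw|^2+|\nabla w|^2+\sigma^2|w|^2$. Then
\begin{multline*}
\partial_t(e^{2\sigma t}\mathsf e)
-2\operatorname{div}\big(e^{2\sigma t}\Real\langle\partial_tw,\nabla w\rangle\big)\\
=e^{2\sigma t}\big(2\sigma\mathsf e
+2\Real\langle\partial_tw,\Box w+\sigma^2w\rangle\big).
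\end{multline*}
Since $2\sigma^2|\partial_tw||w|\leq\sigma\mathsf e$, it follows from
\eqref{ineq} that the right-hand side is at least
$-C\sigma^{-1}e^{2\sigma t}F^2$ when $\sigma$ is large.

We integrate over $Z\cap\{\rho_j\geq s\}$. This is the region
$b(x)\leq t\leq t_1$, where
\[
b(x)=\max\{t_p+|x-x_p|,\ s+\ell_j(x)\}.
\]
As $|\nabla b|=1$ almost everywhere, the flux through the lower boundary is
\[
\int_{t=b(x)}e^{2\sigma t}
\big(|\nabla w+\partial_tw\,\nabla b|^2+\sigma^2|w|^2\big)\,dx .
\]
The integrand is nonnegative. On the front $\rho_j=s$ we may take
$\nabla b=\nabla\ell_j$, and
$\nabla\ell_j\cdot(\nabla w+\partial_tw\,\nabla\ell_j)=X_jw$. Using (ii) on
the upper boundary, we obtain
\begin{equation}\label{flux}
\int_{Z\cap\{\rho_j=s\}}e^{2\sigma t}\big(|X_jw|^2+|w|^2\big)\,dx
\leq\frac C\sigma\int_Ze^{2\sigma t}F^2\,dz+C_\sigma\eps^2 .
\end{equation}

We now bound $F$ on the fronts. On $Y\cap\{\rho_j=s\}$ we have $w_j=R-R'$
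and $\T R=\T'R'=0$. Therefore $\T w_j=-2\alpha(X_j)R'$, and
\begin{equation}\label{alpha}
|\alpha(X_j)|\leq C(|X_jw_j|+|w_j|).
\end{equation}
For $j=0$ we also use $-\partial_sw_0=R_1-R_1'$. By \eqref{traces},
\[
\T(R_1-R_1')=-(2\alpha^\mu\partial_\mu+\beta)R-P'(R-R')-2\alpha(X_0)R_1' .
\]
By (iii), the term $P'(R-R')$ is $O(\eps)$. Thus
\begin{equation}\label{beta}
|\beta|\leq C(|X_0\partial_sw_0|+|\partial_sw_0|+|\alpha|+\eps).
\end{equation}

Insert \eqref{alpha} in \eqref{flux} and integrate in $s$, noting that
$ds=dt$ for fixed $x$. The $X_j$ span uniformly on $Y$, and $F=0$ in
$Z\setminus Y$. Summing over $j$, we find that
$\int_Ze^{2\sigma t}|\alpha|^2\,dz$ is bounded by the right-hand side of
\eqref{flux}, with new constants. By \eqref{beta}, the same then holds for
$\beta$. Hence
\[
\int_Ze^{2\sigma t}F^2\,dz\leq\frac C\sigma\int_Ze^{2\sigma t}F^2\,dz
+C_\sigma\eps^2,
\]
with $C$ independent of $\sigma$. It remains to fix $\sigma>2C$.
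\end{proof}

Condition (iii) is not gauge invariant, and it is not a condition on the
data. Without it, \eqref{beta} would contain two derivatives of $R-R'$,
which the energy does not control. The purpose of the trial gauge is to
achieve (iii).

\section{Lipschitz stability of the gauge classes}\label{sec:stability}

We now prove Theorem~\ref{thm:stab}. Let $\eps=\|U-\tilde U\|_*$. If
$\eps\geq\eps_0$, for a small constant $\eps_0$ chosen below, then
\eqref{stab} holds with $(A',Q')=(\tA,\tQ)$ because of the a priori bound.
So assume that $\eps<\eps_0$.

Let $\Pi$ and $\tilde\Pi$ be the parallel transports for the direction
$\omega_0$. The trial gauge is
\begin{equation}\label{trial}
\varphi:=\Pi\,\tilde\Pi^{-1}.
\end{equation}
It is unitary, and it equals $I$ when $t\leq-1$ or $|x-t\omega_0|\geq2$. For
$t\geq1$ it is constant along the rays, so there
\[
\varphi(t,x)=B(x-t\omega_0),
\]
where $B$ is unitary and $B(y)=I$ for $|y|\geq2$. By \eqref{traces}, $\Pi$
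and $\tilde\Pi$ are the values of $u_0$ and $\tu_0$ on the front. Reading
them at $t=2$, we get
\begin{equation}\label{defect}
\|B-I\|_{C^2}\leq C\eps .
\end{equation}
If $\eps_0$ is small, the principal logarithm of $B$ is therefore smooth and
skew-Hermitian, and $\|\log B\|_{C^2}\leq C\eps$.

The trial gauge need not equal $I$ outside a compact set, so we remove its
defect $B$ gradually along the rays. Fix a smooth function $\eta$ with
$\eta=0$ for $t\leq1$ and $\eta=1$ for $t\geq2$, and set
\begin{equation}\label{corrected}
\phi(t,x):=\exp\big(-\eta(t)\log B(x-t\omega_0)\big)\,\varphi(t,x).
\end{equation}
Then $\phi$ is unitary and equals $I$ outside $\{|t|\leq2,\ |x|\leq4\}$. The
operator $P':=\phi\tP\phi^{-1}$ comes from a pair
$(A',Q')\in\langle\tA,\tQ\rangle$, and $u_j':=\phi\tu_j$ are progressing
waves for it.

We apply Proposition~\ref{prop:key} with $p=(-6,0)$, $t_1=2$ and $Y=Z$. The
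vectors $(1,\omega_j)$ form a basis of $\R^{1+n}$, and (i) is empty. Since
$\phi=I$ for $t\geq2$, condition (ii) holds with $C\eps$ in place of $\eps$.
For the direction $\omega_0$,
\[
R'=\phi\,\tilde\Pi=\exp(-\eta\log B)\,\Pi,\qquad R=\Pi,
\]
so (iii) follows from \eqref{defect}. For $m$ large, the a priori bounds
required in Proposition~\ref{prop:key} are uniform, by
Proposition~\ref{prop:waves} and \eqref{corrected}. The coefficients of
$P-P'$ are supported in $Z$, and \eqref{stab} follows.

To prove the last statement, let $w_j=u_j-\tu_j$ and
\[
V_j(z,s):=\int_s^{\rho_j(z)}w_j(z,s')\,ds' .
\]
Then $V_jH(\rho_j-s)$ is the difference of the two solutions that equal
$(\rho_j-s)_+I$ for $t<-1$. Cutting off their Cauchy data at $t=-2$ outside
a large ball does not change them on $\M_j$. It makes these data bounded in
$H^1\times L^2$, uniformly for the values of $s$ that occur in $\M_j$. The
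propagation is free for $t\geq2$, so
\[
\|V_j\|_{L^2(\M_j)}\leq C\|S-\tilde S\| .
\]
By Proposition~\ref{prop:waves}, $V_j$ is bounded in $C^l(\M_j)$ when $m$ is
large. For $l$ large in terms of $\mu$ and $n$, interpolation on the convex
body $\M_j$ gives $\|V_j\|_{C^3(\M_j)}\leq C\|S-\tilde S\|^\mu$. Since
$w_j=-\partial_sV_j$, we conclude that
$\|U-\tilde U\|_*\leq C\|S-\tilde S\|^\mu$. This completes the proof of
Theorem~\ref{thm:stab}.

\section{Preliminaries for lateral data}\label{sec:slab}

In this section we work with the extended pairs of
Section~\ref{sec:exterior} and determine the gauge class in the slab
\[
\mathcal S:=(-\tau,\tau)\times\R^n,\qquad\tau:=T-\diam\Omega>0 .
\]
The argument adapts \cite{AFO1} to systems with first order terms.
Lemmas~\ref{lem:carleman} and \ref{lem:obs} are classical, see
\cite{LRS,KK}; we include their short proofs. The three lemmas hold for any
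pair.

\begin{lemma}\label{lem:carleman}
Let $\psi=|x-x_0|^2-\gamma(t-t_0)^2$ with $0<\gamma<1$, and let
$K\subset\{\psi>0\}$ be compact. For all large $\sigma$ and all smooth $v$
supported in $K$,
\[
\sigma\int e^{2\sigma\psi}\big(|\partial v|^2+\sigma^2|v|^2\big)\,dz
\leq C\int e^{2\sigma\psi}|\Box v|^2\,dz .
\]
\end{lemma}

\begin{proof}
We may take $(t_0,x_0)=0$. Let $g=e^{\sigma\psi}v$ and
$\kappa=|x|^2-\gamma^2t^2$. Then $e^{\sigma\psi}\Box v=(P_++P_-)g$, where
\[
P_+=\Box-4\sigma^2\kappa,\qquad
P_-=4\sigma(\gamma t\partial_t+x\cdot\nabla)+2\sigma(\gamma+n)
\]
are symmetric and antisymmetric, respectively. Fix $\theta\in(\gamma,1)$.
Using $\|P_+g+4\sigma\theta g\|^2\geq0$, we get
\begin{align*}
\|(P_++P_-)g\|^2&\geq([P_+,P_-]g,g)-8\sigma\theta(P_+g,g)-16\sigma^2\|g\|^2\\
&=8\sigma\int\big((1-\theta)|\nabla g|^2+(\theta-\gamma)|\partial_tg|^2\big)dz\\
&\quad+32\sigma^3\int\big(|x|^2-\gamma^3t^2+\theta\kappa\big)|g|^2dz
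-16\sigma^2\|g\|^2 .
\end{align*}
The factor of $|g|^2$ in the last integral is at least $\psi$, which is
positive on $K$. The lemma follows.
\end{proof}

For $p=(t_p,x_p)\in(-\tau,\tau)\times\overline\Omega$, let
\[
W_p:=\{(t,x):\ |t|<T,\ |x-x_p|>|t-t_p|\}
\]
be the exterior of the light cone at $p$.

\begin{lemma}\label{lem:uc}
If a distribution $v$ solves $Pv=0$ in $\R^{1+n}$ and vanishes in
$W_p\cap\Oo$, then it vanishes in $W_p$.
\end{lemma}

\begin{proof}
Consider a light ray through a point of $W_p$ with $x\in\overline\Omega$.
The function $|x-x_p|^2-(t-t_p)^2$ is affine along the ray, so it is
nondecreasing in one direction. Follow the ray in that direction to its last
point with $x\in\overline\Omega$. There $|t|\leq|t_p|+\diam\Omega<T$, so
just beyond that point the ray lies in $W_p\cap\Oo$. For a system with
principal part $\Box I$, the wave front set of a solution is a union of null
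bicharacteristics; see \cite[Theorem 26.1.1]{Ho} and \cite{De}. Hence $v$ is
smooth in $W_p$.

Fix $c>0$ and let $\psi=|x-x_p|^2-\gamma(t-t_p)^2$. If $\gamma<1$ is close
enough to $1$, the compact set $K=\{x\in\overline\Omega,\ \psi\geq c\}$ is
contained in $W_p$. Let $\chi(\psi)$ vanish for $\psi\leq c$ and equal $1$
for $\psi\geq2c$. Let $v_1$ equal $\chi(\psi)v$ on $K$ and $0$ elsewhere. It
is smooth, because $v=0$ in $W_p\cap\Oo$. Outside $\{c\leq\psi\leq2c\}$ it
satisfies $|\Box v_1|\leq C(|v_1|+|\partial v_1|)$. By
Lemma~\ref{lem:carleman},
\[
\int e^{2\sigma\psi}|v_1|^2\,dz\leq Ce^{4\sigma c}
\]
for all large $\sigma$. Thus $v=0$ on $K\cap\{\psi>2c\}$. Since
$\psi\geq|x-x_p|^2-(t-t_p)^2$ and $c>0$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:obs}
Let $k>n/2$ be an integer. There is an open set $O\Subset\Oo$ such that
every smooth solution of $Pu=0$ satisfies
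\[
|u(p)|\leq C\|u\|_{H^k(O)},\qquad p\in(-\tau,\tau)\times\overline\Omega .
\]
\end{lemma}

\begin{proof}
Since $T>\diam\Omega$, we can choose $x_0\notin\overline\Omega$, numbers
$\gamma<1$ and $T_1\in(\tau,T)$, and $\chi\in C_0^\infty(\R^n)$ equal to $1$
near $\overline\Omega$, such that
\[
0<4c\leq|x-x_0|^2<\gamma T_1^2\qquad\text{on }\supp\chi
\]
for some $c$. Let $O$ be the product of $(-T_1,T_1)$ with a small
neighborhood of $\supp\nabla\chi$. For $|t|<T_1$, the vector
$V=(\chi\,\partial^\iota u)_{|\iota|\leq k-1}$ satisfies
\[
|\Box V|\leq C(|V|+|\partial V|)+h,\qquad\|h\|_{L^2}\leq C\|u\|_{H^k(O)} .
\]
Let $\mathsf e(t)=\int(|V|^2+|\partial V|^2)\,dx$, and let
$\overline{\mathsf e}$ be its maximum over $|t|\leq T_1$. The energy
inequality gives $\overline{\mathsf e}\leq C(\mathsf e(t)+\|h\|^2)$ for
every such $t$.

Let $\psi=|x-x_0|^2-\gamma t^2$. On the support of $V$ we have $\psi<0$ for
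$|t|\geq T_1$, and $\psi\geq3c$ for $|t|\leq t_*$ with some $t_*>0$. Apply
Lemma~\ref{lem:carleman} to $\chi_1(\psi)V$, where $\chi_1$ rises from $0$
to $1$ on $[c,2c]$. We obtain
\[
e^{6\sigma c}\int_{-t_*}^{t_*}\mathsf e(t)\,dt
\leq Ce^{4\sigma c}\,\overline{\mathsf e}+C_\sigma\|h\|^2 .
\]
For large $\sigma$, the two inequalities give
$\overline{\mathsf e}\leq C\|h\|^2$. The Sobolev embedding in $x$ finishes
the proof.
\end{proof}

Let $E:=G-G^*$. Then $PEf=0$ and $E^*=-E$. By
Proposition~\ref{prop:exterior},
\begin{equation}\label{EE}
Ef=\tE f\quad\text{in }\Oo,\qquad f\in\mathcal E'(\Oo).
\end{equation}

\begin{proposition}\label{prop:slab}
There is a smooth $\phi:\mathcal S\to U(N)$, equal to $I$ in
$\mathcal S\cap\Oo$, such that $\tP=\phi^{-1}P\phi$ and $Ef=\phi\,\tE f$ in
$\mathcal S$ for all $f\in C_0^\infty(\Oo)$.
\end{proposition}

\begin{proof}
Fix $p\in(-\tau,\tau)\times\overline\Omega$ and $c\in\C^N$, and let $k$ be
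the integer with $n/2<k\leq n/2+1$. By Lemma~\ref{lem:obs} and the
Hahn--Banach theorem, there is $h\in H^{-k}(\R^{1+n})$, supported in
$\overline O$, such that
\[
\langle u(p),c\rangle=(u,h)\qquad\text{for all smooth solutions of }Pu=0 .
\]
Taking $u=Ef$ with an arbitrary test function $f$, we get
$Eh=E(c\,\delta_p)$. In particular $Eh=0$ in $W_p$. By \eqref{EE},
$\tE h=0$ in $W_p\cap\Oo$, and Lemma~\ref{lem:uc} gives $\tE h=0$ in $W_p$.

Now let $\tu$ be a smooth solution of $\tP\tu=0$ with compactly supported
Cauchy data at $t=t_p$. Regard $(\tu,h)$ as a functional of these data. By
the energy estimates it is bounded on $H^k(\R^n)\times H^{k-1}(\R^n)$. We
claim that it is supported at $x_p$. Indeed, $\tu=\tE f$ with
$f=\tP(\eta(t)\tu)$, where $\eta$ rises from $0$ to $1$ in a short interval
around $t_p$. If the data vanish near $x_p$ and the interval is short
enough, then $\supp f\subset W_p$. Hence $(\tu,h)=-(f,\tE h)=0$.

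By the choice of $k$, an element of $H^{-k}(\R^n)$ supported at a point is a
multiple of the Dirac mass, and an element of $H^{1-k}(\R^n)$ supported at a
point is zero. Therefore $(\tu,h)=\langle\tu(p),\tilde c\rangle$ for some
$\tilde c\in\C^N$. For $f\in C_0^\infty(\Oo)$, relation \eqref{EE} now gives
\[
\langle Ef(p),c\rangle=(Ef,h)=(\tE f,h)=\langle\tE f(p),\tilde c\rangle .
\]
Letting $c$ run through a basis, we obtain a matrix $\phi(p)$ with
\begin{equation}\label{phi}
Ef(p)=\phi(p)\,\tE f(p),\qquad f\in C_0^\infty(\Oo).
\end{equation}
For $p\in\mathcal S\cap\Oo$, this holds with $\phi(p)=I$.

Next we show that the functions $\tE f$, $f\in C_0^\infty(\Oo)$, realize
every $1$-jet at every $p\in(-\tau,\tau)\times\overline\Omega$. Let $\zeta$
be a combination of $\delta_p$ and its first derivatives that annihilates
all of them. Then $\tE\zeta=0$ in $\Oo$. Applying Lemma~\ref{lem:uc} with
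all admissible vertices, we get $\tE\zeta=0$ in $\mathcal S$. So $\zeta$
annihilates $\tE f$ for all $f\in C_0^\infty(\mathcal S)$. These solutions
have arbitrary compactly supported Cauchy data at $t_p$, hence $\zeta=0$.

In particular, there are $f_1,\dots,f_N$ for which the $\tE f_i$ are
linearly independent near $p$. Then \eqref{phi} shows that $\phi$ is smooth
near $p$. The operator $P\phi-\phi\tP$ has order one and annihilates every
$\tE f$, so it vanishes. Its first order part gives $d\phi=\phi\tA-A\phi$,
and hence $d(\phi^*\phi)=[\phi^*\phi,\tA]$. Since $\phi=I$ in
$\mathcal S\cap\Oo$ and $\mathcal S$ is connected, $\phi^*\phi=I$ in
$\mathcal S$.
\end{proof}

\section{Determination of the gauge class in the causal
region}\label{sec:causal}

We now prove Theorem~\ref{thm:main}.

Suppose first that the pairs are gauge equivalent in $\D$, with
$\phi|_\Sigma=I$. Let $\tu$ be the forward solution for $\tP$ with Dirichlet
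data $f\in C_0^\infty(\Sigma)$. It vanishes near and below the lower
boundary of $\D$. Thus $\phi\tu$, extended by zero, solves the forward
problem for $P$ in $\{t<T-\dist(x,\partial\Omega)\}$. By the energy
inequality, that problem has only one solution in this region. Hence
$\Lambda f=\tilde\Lambda f$.

Conversely, let $\Lambda=\tilde\Lambda$. Extend the pairs as in
Section~\ref{sec:exterior}, and let $\phi$ be given by
Proposition~\ref{prop:slab}. Continue $\phi$ to all times by solving
$\partial_t\phi=\phi\tA_0-A_0\phi$. It remains unitary, and it equals $I$ in
$\Oo$. Replacing $\tP$ by $\phi\tP\phi^{-1}$, we may assume that
\begin{equation}\label{normal}
A_0=\tA_0\ \text{ everywhere},\qquad P=\tP\ \text{ in }\N:=\mathcal S\cup\Oo,
\end{equation}
and that $Ef=\tE f$ in $\mathcal S$ for $f\in C_0^\infty(\Oo)$. We must show
that $P=\tP$ in $\D$.

If $f\in C_0^\infty(\Oo)$ is supported in $t>-\tau$, then $Gf=\tG f$ in
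$\mathcal S$, by \eqref{normal}. If it is supported in $t<\tau$, then
$G^*f=\tG^*f$ in $\mathcal S$, for the same reason. Since $Ef=\tE f$ in
$\mathcal S$, both equalities hold in both cases. A partition of unity,
density and Proposition~\ref{prop:exterior} give
\begin{equation}\label{GN}
Gf=\tG f\ \text{ and }\ G^*f=\tG^*f\ \text{ in }\N,\qquad
f\in\mathcal E'(\Oo).
\end{equation}
These statements are invariant under the reflection $t\mapsto-t$. It is
therefore enough to consider a point $p=(t_p,x_p)\in\D$ with $t_p<0$. Let
\[
Z=\{t_p+|x-x_p|\leq t\leq0\},\qquad Y=Z\cap\{x\in\overline\Omega\}.
\]

Since $\dist(x_p,\partial\Omega)<t_p+T$, there is an open ball
$\mathcal B\subset\R^n\setminus\overline\Omega$ with
\begin{equation}\label{reach}
t_p-|x_p-y|>-T,\qquad y\in\mathcal B .
\end{equation}
For each $x\in\overline\Omega$, the directions $(x-y)/|x-y|$ with
$y\in\mathcal B$ fill an open subset of the sphere. By compactness, we can
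choose $y_0,\dots,y_J\in\mathcal B$ so that the vector fields $X_j$ of the
phases $\rho_j=t-|x-y_j|$ span $\R^{1+n}$ at every point of $Y$. Choose
$r_0<T$ so that the closed balls of radius $r_0$ around the $y_j$ are
disjoint from $\overline\Omega$.

By \eqref{reach} and the triangle inequality, $-T<\rho_j\leq0$ on $Z$. For
$-T<s<T-r_0$, the sources \eqref{source} belong to $\mathcal E'(\Oo)$. They
are the same for both pairs, because $A=\tA$ in $\Oo$. By \eqref{GN}, the
corresponding spherical waves satisfy
\begin{equation}\label{same}
u_j=\tu_j\qquad\text{in }\N\cap\{\rho_j\geq s\}.
\end{equation}

Let $\Pi$ and $\tilde\Pi$ be the parallel transports for the phase $\rho_0$.
In a neighborhood of $Z$, define the trial gauge
\[
\varphi:=\Pi\,\tilde\Pi^{-1}.
\]
For $|x-y_0|\leq r_0$ it equals $I$, because the connections agree there. In
particular it is smooth across the axis. At the other points of $\N$ in this
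neighborhood it equals $I$ by \eqref{same} and \eqref{traces}. So this time
the trial gauge has no defect, and it needs no correction.

Let $P'=\varphi\tP\varphi^{-1}$ and $u_j'=\varphi\tu_j$. The set
$Z\setminus Y$ and a neighborhood of $\{t=0\}$ are contained in $\N$. Hence
conditions (i) and (ii) of Proposition~\ref{prop:key} hold with $t_1=0$ and
$\eps=0$. For the phase $\rho_0$ we have $R'=\varphi\tilde R=R$, so (iii)
holds with $\eps=0$ too. We conclude that $P=\varphi\tP\varphi^{-1}$ in $Z$.

By \eqref{normal}, the time component of this relation reads
$\partial_t\varphi=[\varphi,A_0]$. Every point of $Z$ is joined to
$\{t=0\}$, where $\varphi=I$, by a vertical segment in $Z$. Thus
$\varphi=I$ and $P=\tP$ in $Z$, and in particular at $p$. All the gauge
transformations that we have made are equal to $I$ on $\Sigma$. This
completes the proof of Theorem~\ref{thm:main}.

\section{Concluding Remarks}

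Geometric optics reduces the recovery of a time-dependent connection to the
inversion of a non-abelian light ray transform. Our proofs do not invert
that transform. They use the parallel transport to select a representative
of the gauge class, and then use the part of the wave behind the front. This
is why the estimate \eqref{stab} is Lipschitz, although the light ray
transform does not see timelike singularities.

The region $\D$ in Theorem~\ref{thm:main} cannot be enlarged. We do not
claim that the condition $T>\diam\Omega$ is sharp. It is needed only in
Section~\ref{sec:slab}. The argument of Section~\ref{sec:causal} applies for
any $T$ once the conclusion of Proposition~\ref{prop:slab} is known in some
slab around $t=0$.

We have not solved the version of the problem stated in \cite{CLOP}, in
which sources and receivers lie in a thin tube around one world line. In
that geometry the causal region contains no complete time slice, and we have
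no substitute for Proposition~\ref{prop:slab}.

\end{document}
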